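\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\bf\Large The inverse problem for the Fermi curve\\[3pt] of the doubly periodic Schr\"odinger operator}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\parbox{0.9\textwidth}{
{\bf Abstract.}\ For the equation $-\Delta u+q(x)u=\lambda u$ in the plane, with $q$ smooth, real and doubly periodic, we solve the inverse spectral problem at each single energy below the lowest antiperiodic eigenvalue. This range extends into the first spectral band, up to its first van Hove energy. The complex Fermi curve has one convex oval, possibly a point, for each dual lattice vector; in particular the real Fermi curve is strictly convex. The areas of the ovals determine the curve. Apart from symmetry, rapid decay and one inequality, they are arbitrary. For a given curve, there is one potential for each choice of points on half of the noncentral ovals, so the isospectral sets are tori.}}

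\bigskip
\noindent{\bf Key words:} inverse spectral problem; periodic Schr\"odinger operator; Fermi curve; isospectral torus; obstacle problem

\smallskip
\noindent{\bf MSC:} 35R30, 35J10, 14H70, 35R35

\medskip\hrule

\section{Introduction}

Consider the equation $-\Delta u+q(x)u=0$ on $\RR^2$, where $q$ is real, smooth and periodic with respect to a lattice $\Gamma$. Any other real energy $\lambda$ is covered by replacing $q$ with $q-\lambda$. A Bloch solution with exponent $\zeta=\eta+i\xi\in\CC^2$ is a solution of the form $e^{\zeta\cdot x}$ times a periodic function. The object of this article is the complex Fermi curve
\[
F(q)\;=\;\{\zeta\in\CC^2:\ \text{there is a nonzero Bloch solution with exponent }\zeta\}.
\]
Its points with $\eta=0$ form the real Fermi curve of solid-state physics. We ask which curves occur and which potentials have a given curve.

In one dimension such questions have complete answers. Hill spectra are parametrized by one free number per gap \cite{MO,GT}, and the isospectral sets are tori \cite{MT}. On an interval, P\"oschel and Trubowitz \cite{PT} give global spectral coordinates. Brown, Schmidt, Shipman and Wood \cite{BSSW}, motivated by the Fermi surfaces of bilayer graphs \cite{Sh}, show that the Dirichlet spectrum and the asymmetry function are independent data that determine the potential. We seek a bijection of this kind in two dimensions, with the Fermi curve itself as part of the data.

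The problem at one energy goes back to Dubrovin, Krichever and Novikov \cite{DKN}. Veselov and Novikov \cite{VN} constructed finite-gap potentials, which in general are only quasiperiodic, and Natanzon \cite{Na} gave conditions for them to be nonsingular. Krichever \cite{Kr} described the curve of a periodic potential near infinity and proved density of finite-gap potentials; see also \cite{FKT}. The closest earlier result is that of Ilina, Krichever and Nekrasov \cite{IKN}. For positive real-analytic $q$, they show by deformation that $F(q)$ is an $M$-curve with one pole of the Bloch function on each oval but one, and they observe that this topological type persists until $0$ becomes a periodic or antiperiodic eigenvalue. They point out that double periodicity imposes further transcendental equations on the curve, and they describe the general periodic theory as open. For a discrete model, dimers with positive weights, Kenyon and Okounkov \cite{KO} obtained a bijection in which the areas of the holes of an amoeba are among the coordinates.

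Let $\lambda_a(q)$ be the lowest antiperiodic eigenvalue of $-\Delta+q$, that is, the lowest eigenvalue for the conditions $u(x+\gamma)=\chi(\gamma)u(x)$ as $\chi$ runs over the three nontrivial characters $\Gamma\to\{\pm1\}$. It lies strictly above the bottom of the spectrum. We solve the inverse problem for all $q$ with $\lambda_a(q)>0$. Theorem~\ref{thm:structure} describes $F(q)$. It shows in particular that the Fermi curves of \emph{every} smooth doubly periodic Schr\"odinger operator are strictly convex ovals at all energies between the bottom of the spectrum and $\lambda_a$; near the bottom this follows from \cite{KS}. The main result is Theorem~\ref{thm:main} in section~\ref{sec:bijection}. It states that the areas of the ovals of $F(q)$, together with one Dirichlet point on each pair of opposite noncentral ovals, are global coordinates for these potentials, and it identifies their range.

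We take the use of areas from \cite{KO}, the idea of deforming the potential from \cite{Kr,IKN}, and the finite-gap construction from \cite{VN}. The new ingredients are a reduction of the periodicity conditions to an obstacle problem, which controls the curve also inside the spectrum, and an a priori estimate of the potential by the areas.

\smallskip
We identify real vectors such as $x,\eta,\xi$ with complex numbers and write $z=x_1+ix_2$. The mean over a period cell is $\av{\cdot}$. The following sets are used throughout.
\begin{align*}
\Lambda&=\{b\in\RR^2:\ b\cdot\gamma\in\pi\ZZ\ \text{for all }\gamma\in\Gamma\}\qquad(\text{so $2\Lambda$ is the dual lattice})\\
\Lambda_+&=\text{a set containing one element of each pair }\pm b\in\Lambda\setminus\{0\}\\
\s&=\text{the Fr\'echet space of sequences that are }O(|b|^{-m})\text{ for every }m\\
\Q&=\{q\in C^\infty(\RR^2/\Gamma,\RR):\ \lambda_a(q)>0\}
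\end{align*}
Since $\lambda_a$ is continuous and concave, $\Q$ is open and convex. It contains $0$. On $\CC^2$ we use the holomorphic coordinates $(\kappa,\eps)$ defined by
\[
\zeta\cdot x=\kappa z+\eps\bar z,\qquad\text{so that}\qquad \eta=\eps+\bar\kappa,\quad i\xi=\eps-\bar\kappa .
\]
With $\kappa_b=i\bar b$, the real plane $\xi=b$ is $\eps=\overline{\kappa-\kappa_b}$. The curve $F(q)$ is invariant under $\zeta\mapsto-\zeta$ and under the group $\T$ generated by the antiholomorphic involutions $\tau_b:(\eta,\xi)\mapsto(\eta,2b-\xi)$, $b\in\Lambda$. This group contains the translations of $\xi$ by $2\Lambda$. Finally, fix $r>0$ and parallelogram contours $C_N$, centered at $0$ and exhausting the $\kappa$-plane, such that the points $\kappa_b$ are at least $8r$ from one another and at least $4r$ from every $C_N$.

\section{Basic properties of profiles}

One half of the Fermi curve will turn out to be a graph $\eps=e(\kappa)$. This section studies the functions $e$ that occur, without reference to a potential.

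Let $s_b=1$ for $b\ne0$ and let $s_0=\pm1$. For $e:\CC\to\CC$ define the \emph{holes} and their signed \emph{areas} by
\[
K_b=\big\{\kappa:\ e(\kappa)=s_b\,\overline{(\kappa-\kappa_b)}\big\},\qquad A_b=4s_b|K_b|\qquad(b\in\Lambda).
\]
We call $e$ a \emph{profile} if, for some choice of $s_0$,
\begin{enumerate}
\item[(P1)] $e$ is odd, tends to $0$ at infinity, and $|e(\kappa)-e(\kappa')|\le|\kappa-\kappa'|$;
\item[(P2)] the holes are pairwise disjoint and $e$ is holomorphic off their union;
\item[(P3)] $(A_b)\in\s$.
\end{enumerate}
By (P1), $K_b$ is the fixed set of the nonexpansive map $\kappa\mapsto\kappa_b+s_b\overline{e(\kappa)}$, which has bounded range. So it is nonempty, compact and convex, and it shrinks to $\kappa_b$ as $|b|\to\infty$. If $K_0=\{0\}$, either sign $s_0$ may be used.

On the graph of $e$ we have $\xi=b$ over $K_b$ if $s_b=1$, and $\eta=0$ over $K_0$ if $s_0=-1$. The holes are therefore automatically disjoint unless $s_0=-1$. In that case $K_0\cap K_b\subset\{\kappa_b/2\}$ and
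\begin{equation}\label{half}
\kappa_b/2\in K_0\iff \kappa_b/2\in K_b ,
\end{equation}
and disjointness says that the symmetric convex set $S=\xi(K_0)$, of area $-A_0$, contains no nonzero point of $\Lambda$. Put
\[
\Omega=\CC\setminus\bigcup_b\operatorname{int}K_b,\qquad \Sigma=\{(\kappa,e(\kappa)):\kappa\in\Omega\},\qquad X=\T\Sigma .
\]

\begin{lemma}\label{lem:geom}
Let $e$ be a profile.
\begin{enumerate}
\item $\displaystyle e(\kappa)=\frac1\pi\sum_bs_b\int_{K_b}\frac{d^2t}{\kappa-t}$.
\item Each hole is either a point or is bounded by an analytic curve of positive curvature, called an \emph{oval}. The function $e|_\Omega$ extends holomorphically to a neighborhood of $\Omega$, and $|e'|<1$ in $\operatorname{int}\Omega$.
\item $X$ is an analytic curve. Its only singularities are ordinary double points, which are the points over the one-point holes and their translates. The sheet $\Sigma$ meets the other sheets only over the sets $\partial K_b$.
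\item In a family of profiles with areas bounded in $\s$, $e\to0$ at infinity uniformly, and the sequences $(\operatorname{diam}K_b)$ are bounded in $\s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $e$ is Lipschitz, $\bar\partial e=\sum s_b1_{K_b}$, and (1) follows from Liouville's theorem. So $e$ is holomorphic in the connected set $\operatorname{int}\Omega$. There $|e'|\le1$, and the inequality is strict by the maximum principle, since $e$ is bounded. Hence a hole without interior contains no segment and is a point.

If $K_b$ has interior, let $\varphi$ map the exterior of a disc conformally onto the exterior of $K_b$. On the circle, $\zeta\circ\varphi$ has constant imaginary part or constant real part. By reflection, $\varphi$ and $e\circ\varphi$ continue across the circle. The derivative $\varphi'$ does not vanish there, because the exterior angles of a convex body are less than $2\pi$. On the oval, $e'=s_b\bar T^2$, where $T$ is the unit tangent. Hopf's lemma for $\log|e'|$ shows that $\arg e'$ has nonzero tangential derivative. This proves (2).

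If equality holds in (P1) for $\kappa\neq\kappa'$, the segment joining these points avoids $\operatorname{int}\Omega$ and so lies in one hole. Thus the proper function $\eta=e+\bar\kappa$ is injective on $\Omega$, except that it vanishes on $\partial K_0$ when $s_0=-1$. The group $\T$ preserves $\eta$, and the sets $S+2b$ are disjoint. Therefore $\Sigma$ meets another sheet only over some $\partial K_b$, and that sheet is $\tau_b\Sigma$. Along an oval it is the analytic continuation of $\Sigma$. At a one-point hole the two slopes are $e'$ and $1/\overline{e'}$, which differ. This proves (3).

The Cauchy transform of a set of area $m$ is at most $2\sqrt{m/\pi}$. So in (4), $|e|\le C$, each $K_b$ lies within $C$ of $\kappa_b$, and by (1), $e\to0$ uniformly. For large $b$, subtract from $e$ the $b$-th term in (1). The remainder is holomorphic and small in $|\kappa-\kappa_b|<r$, so its derivative is at most $\frac12$ on $K_b$. For $\kappa,\kappa'\in K_b$ this gives $|\kappa-\kappa'|=|e(\kappa)-e(\kappa')|\le4\sqrt{|K_b|/\pi}+\frac12|\kappa-\kappa'|$.
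\end{proof}

\begin{lemma}\label{lem:compact}
Let $e_n$ be profiles with areas bounded in $\s$. A subsequence with constant $s_0$ converges uniformly to a function $e$, and one of the following holds.
\begin{enumerate}
\item $e$ is a profile, the areas converge in $\s$, and each hole converges in the Hausdorff metric.
\item $s_0=-1$, and for some primitive $b\in\Lambda$ we have $e(\kappa_b/2)=-\bar\kappa_b/2$ and $\kappa_b/2\in\Omega_n$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:geom}(4) and the Arzel\`a--Ascoli theorem, there is a limit satisfying (P1). Every neighborhood of its hole $K_b$ eventually contains $K_b^n$, so $e$ is holomorphic off its holes. If these are disjoint, localizing the convergence $\bar\partial e_n\to\bar\partial e$ gives $|K_b^n|\to|K_b|$. With convexity, this yields (1). Otherwise $s_0=-1$, and the convex set $K_0$ contains $\kappa_b/2$ for some primitive $b$. By (\ref{half}) this point is in neither $K_0^n$ nor $K_b^n$. For large $n$ it is in no other hole of $e_n$, since it belongs to $K_b$.
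\end{proof}

We need one result on free boundaries, due to Caffarelli \cite{Ca}: if $v\ge0$ solves $\Delta v=1_{\{v>0\}}$, then every pure second derivative of $v$ has $\liminf\ge0$ as a point of $\partial\{v>0\}$ is approached from $\{v>0\}$.

\begin{proposition}\label{prop:areas}
A profile is determined by its areas and depends continuously on them. Among the real even sequences in $\s$ with $A_b\ge0$ for $b\ne0$, those that occur form an open set
\begin{equation}\label{range}
A_0>-a_*\big((A_b)_{b\ne0}\big),\qquad\text{where}\quad 0<a_*\le|\RR^2/2\Lambda| .
\end{equation}
\end{proposition}

\begin{proof}
{\em Uniqueness.} For a profile put $\rho=\sum s_b1_{K_b}$ and
\begin{equation}\label{Ug}
U=\tfrac2\pi\log|\cdot|*\rho,\qquad g_b=|\kappa-\kappa_b|^2-s_bU .
\end{equation}
Then $\partial U=e$ and $\Delta U=4\rho$. By (P1), $g_b$ is convex. It attains its minimum $c_b$ exactly on $K_b$. For two profiles with the same $s_0$, the difference $W=U^2-U^1$ therefore satisfies
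\begin{equation}\label{order}
\max_{K_b^1}s_bW\;\le\;c_b^1-c_b^2\;\le\;\min_{K_b^2}s_bW .
\end{equation}
If all areas agree, then $W=O(|\kappa|^{-1})$ and $\nabla W=O(|\kappa|^{-2})$, and (\ref{order}) gives $-\int|\nabla W|^2=\int W\Delta W\ge0$. Hence $e^1=e^2$.

{\em Openness and continuity.} Let $e$ be a profile with areas $A$, and let $A^n\to A$. We may assume $s_0A_0^n\ge0$, treating the two signs separately if $A_0=0$. Let $N_b$ be the closed $\delta$-neighborhoods of the holes, with $\delta$ so small that they are disjoint. Consider functions $\rho_b$ with
\[
0\le\rho_b\le1_{N_b},\qquad\int\rho_b=|A_b^n|/4 ,
\]
put $\rho=\sum s_b\rho_b$, and define $U$ and $g_b$ by (\ref{Ug}). On this weakly compact convex set the functional
\[
\sum_b\int|\kappa-\kappa_b|^2\rho_b-\frac12\int U\rho
\]
is weakly continuous. It is strictly convex, since its second variation is $\frac14\int|\nabla\dot U|^2$. So it has a unique minimizer, and $\rho$ is even for this minimizer. The minimizer is characterized by the property that each $\rho_b$ minimizes $\int g_b\rho_b$ under its constraints. This means that, on $N_b$, $\rho_b=1$ where $g_b<c_b$ and $\rho_b=0$ where $g_b>c_b$, for some $c_b\ge\min_{N_b}g_b$. The property passes to weak limits, and for the data $A$ it holds with $\rho_b=1_{K_b}$. Consequently $e_n:=\partial U^n\to e$ uniformly.

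For the profile $e$, the function $g_b$ exceeds its minimum on $\partial N_b$ by some $\delta'>0$ independent of $b$. It is within $\delta'/2$ of its minimum on a neighborhood of $K_b$ of fixed width. For large $n$ that neighborhood has area greater than $|A_b^n|/4$, for all $b$. Hence $K_b^n:=N_b\cap\{g_b^n\le c_b^n\}$ lies in the interior of $N_b$. In $N_b$ we have $\Delta g_b^n=4(1-\rho_b)$. So $g_b^n$ is harmonic on the set $\{g_b^n<c_b^n\}$, which must then be empty. Since $g^n_b\in W^{2,p}$, its Laplacian vanishes almost everywhere on the level set $K_b^n$. Thus $v=(g_b^n-c_b^n)/4\geq0$ solves $\Delta v=1_{\{v>0\}}$ in $N_b$.

Off the sets $K_b^n$, the Hessian of $U^n$ has eigenvalues $\pm2|e_n'|$. Caffarelli's result gives $\limsup|e_n'|\le1$ at these sets. Also $e_n'\to0$ on $C_N$ as $N\to\infty$. By the maximum principle, $|e_n'|\le1$ off the $K_b^n$. On $K_b^n$ we have $e_n=s_b\overline{(\kappa-\kappa_b)}$. Hence $e_n$ satisfies (P1), $g_b^n$ is convex, and $K_b^n$ is exactly the $b$-th hole. So $e_n$ is a profile with areas $A^n$.

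{\em The range.} The profile $e=0$ has $A=0$. If $A_0\ge0$, the set of $t\in[0,1]$ for which $tA$ occurs is open, and it is closed by Lemma~\ref{lem:compact}. So $A$ occurs.

Now compare two profiles with the same $A_b$ for $b\ne0$ and with $A_0^1<A_0^2\le0$. Then $W\to+\infty$ at infinity. The function $\chi=(c_0^2-c_0^1-W)_+$ has compact support and vanishes on $K_0^1$ by (\ref{order}). Using (\ref{order}) again,
\[
\int|\nabla\chi|^2=\int\chi\,\Delta W=4\sum_{b\ne0}\Big(\int_{K_b^2}\chi-\int_{K_b^1}\chi\Big)-4\int_{K_0^2}\chi\;\le\;0 .
\]
Thus $W\ge c_0^2-c_0^1$, and (\ref{order}) gives $c_0^2+c_b^2\le c_0^1+c_b^1$. On the other hand, $g_0+g_b=|\kappa|^2+|\kappa-\kappa_b|^2$. So $c_0+c_b\le|\kappa_b|^2/2$, with equality exactly when $K_0$ meets $K_b$. The second alternative of Lemma~\ref{lem:compact} therefore cannot arise as $A_0$ increases, and the admissible values of $A_0$ form an open half-line containing $0$. The upper bound on $a_*$ is Minkowski's theorem applied to $S$.
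\end{proof}

\section{A structure theorem for the Fermi curve}

Bloch solutions correspond to the kernel of
\[
L(\zeta)=(\partial+\kappa)(\bar\partial+\eps)-q/4
\]
on the torus. This operator is Fredholm of index zero, and its transpose is $L(-\zeta)$. Near a point $\zeta_0$ where the kernel has dimension $m$, Lyapunov--Schmidt reduction replaces $L$ by a holomorphic $m\times m$ matrix $M(\zeta)$ with $M(\zeta_0)=0$. The reduction depends continuously on $q$. The differential of $M$ at $\zeta_0$ is the bilinear form
\begin{equation}\label{dM}
\av{\psi^*\partial\psi}\,d\eps+\av{\psi^*\bar\partial\psi}\,d\kappa
\end{equation}
on Bloch solutions $\psi$ and $\psi^*$ with exponents $\zeta_0$ and $-\zeta_0$. The function $\det M$ is unique up to a nonvanishing factor and vanishes to order at least $m$. It assigns multiplicities to the components of $F(q)$. If $\xi_0=b$, we use real bases, so that $M$ is real on the plane $\xi=b$. If $\zeta_0=0$, we also arrange that $M(-\zeta)=M(\zeta)^t$.

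The behavior at infinity is well understood \cite{Kr,FKT}. We need it in the following form.

\begin{lemma}\label{lem:asym}
The following hold uniformly for $q$ in a bounded subset of $C^\infty$, with $N$ large and fixed.
\begin{enumerate}
\item A point of $F(q)$ with $|\eta|$ large is moved by $\T$ to a point with $\eps=O(1/|\eta|)$.
\item Let $\mathcal N$ be the set of $\kappa$ outside $C_N$ with $|\kappa-\kappa_b|\ge r$ for all $b$. For $\kappa\in\mathcal N$, $\det M$ has exactly one zero with $|\eps|<2r$, and it is simple. It satisfies $\eps=\av q/4\kappa+O(\kappa^{-2})$. The Bloch solution is $e^{\zeta\cdot x}(1+O(1/\kappa))$, with the error measured in $C^1$.
\item For $\kappa_b$ outside $C_N$, in the bidisc $|\kappa-\kappa_b|<2r$, $|\eps|<2r$, the operator reduces to
\[
M=\begin{bmatrix}\eps+O(|b|^{-1})&O(|b|^{-\infty})\\ O(|b|^{-\infty})&\kappa-\kappa_b+O(|b|^{-1})\end{bmatrix},
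\]
with $M_{22}=\overline{M_{11}}$ and $M_{21}=\overline{M_{12}}$ on the plane $\xi=b$. The points of $F(q)$ on this plane with $|\eps|<3r/2$ form a set of diameter $O(|b|^{-\infty})$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the mode $e^{-2ic\cdot x}$, $c\in\Lambda$, the operator $L+q/4$ is multiplication by $(\kappa-\kappa_c)(\eps+\bar\kappa_c)$. The moduli of the two factors add up to at least $|\eta|$. At a point of $F(q)$, one of these products has modulus at most $\|q\|_\infty/4$. This gives (1).

In (2) the products with $c\ne0$, and in (3) those with $c\ne0,b$, exceed a constant times $|\kappa|$. On these modes $L$ is invertible, with inverse of norm $O(1/|\kappa|)$ on each fixed Sobolev space once $|\kappa|$ is large. Eliminating them leaves in (2) the scalar $\kappa\eps-\av q/4+O(1/\kappa)$, to which Rouch\'e's theorem applies. In (3) it leaves a $2\times2$ matrix, whose rows we divide by $\kappa$ and $\eps+\bar\kappa_b$. The entry $M_{21}$ comes from the $b$-th Fourier coefficient of a function bounded in every Sobolev space. The symmetry $\tau_b$ exchanges the two modes, which gives the bound on $M_{12}$ and the conjugation relations. At the points of $F(q)$ with $\xi=b$ we have $|M_{11}|=|M_{12}|$. By Cauchy's estimates, $M_{11}$ is a bi-Lipschitz function on the disc $|\eps|<3r/2$ in that plane.
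\end{proof}

\begin{lemma}\label{lem:FX}
Suppose that $\Sigma\subset F(q)$ for some profile $e$. Then $F(q)=X$ with multiplicity one, $e$ is determined by $F(q)$, and
\begin{equation}\label{trace}
\pi\av q=\sum_{b\in\Lambda}A_b .
\end{equation}
The space of Bloch solutions is one-dimensional at every point of $\Sigma$, except that it may be two-dimensional over a one-point hole with $b\ne0$. Zero is not an antiperiodic eigenvalue. For such $q$ in a bounded subset of $C^\infty$, the areas are bounded in $\s$.
\end{lemma}

\begin{proof}
Since $e\to0$, it agrees far out in $\mathcal N$ with the function of Lemma~\ref{lem:asym}(2). A point of $\mathcal N$ where they agree has $|e|<r$ and so lies in no hole. Thus the set of agreement is open and closed in the connected set $\mathcal N$. Integration over large contours and Lemma~\ref{lem:geom}(1) give (\ref{trace}). By (P1), $|e|\le C$, and $|e|\le r+o(1)$ at infinity, uniformly in $q$. The bound on the areas now follows from Lemma~\ref{lem:asym}(3).

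On each irreducible component of $F(q)$ the function $\eta$ is unbounded, since $(\CC^*)^2$ contains no compact curve. By Lemma~\ref{lem:asym}(1), some image of the component under $\T$ passes over $\mathcal N$ with $|\eps|<2r$, or else enters a bidisc $|\kappa-\kappa_b|<r$, $|\eps|<r$. In the second case it also reaches the boundary of that bidisc. There, after applying $\tau_b$ if necessary, it passes over $\mathcal N$. So the component has multiplicity one and belongs to $X$.

By Lemma~\ref{lem:geom}(3), $\Sigma$ is the closure of the component of $X\setminus\{\xi\in\Lambda\text{ or }\eta=0\}$ that contains the graph over $\mathcal N$. This determines $e$. The same lemma bounds the order of $\det M$, and hence the dimension $m$. If $m=2$ at a double point $\zeta=0$, the linear part of $M$ would be antisymmetric and its determinant a square, which is impossible. Finally, the points of $X$ with $\eta=0$ are
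\begin{equation}\label{realF}
\emptyset\quad(A_0>0),\qquad \{\xi\in2\Lambda\}\quad(A_0=0),\qquad\{\xi\in\partial S+2\Lambda\}\quad(A_0<0).
\end{equation}
None of them has $\xi\in\Lambda\setminus2\Lambda$.
\end{proof}

We call $q$ \emph{regular} if $\Sigma\subset F(q)$ for some profile and the following holds for every $b\ne0$:
\begin{itemize}
\item[(M)] If $K_b$ is a point, the space of Bloch solutions over it is two-dimensional. Otherwise, the line bundle of real Bloch solutions over the oval $\partial K_b$ is nonorientable.
\end{itemize}
In either case, for each $x$ some nonzero real Bloch solution over $\partial K_b$ vanishes at $x$.

\begin{lemma}\label{lem:closed}
Let $q_n$ be regular and let $q_n\to q$ in $C^\infty$. Assume either that $0$ is not an antiperiodic eigenvalue of $q$, or that the areas of $q_n$ converge to those of a profile. Then $q$ is regular, and the profiles, holes and areas of $q_n$ converge to those of $q$.
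\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:compact} to any subsequence. A limit of points of $F(q_n)$ lies in $F(q)$. So the second alternative would put $(\eta,\xi)=(0,b)$ in $F(q)$ with $b$ primitive, and $0$ would be an antiperiodic eigenvalue. If the areas converge to those of a profile, that alternative is excluded by Proposition~\ref{prop:areas}. Hence the limit is a profile with $\Sigma\subset F(q)$. It is unique by Lemma~\ref{lem:FX}.

If $\partial K_b$ is an oval, $F(q)$ is smooth along it. The ovals of $q_n$ and their line bundles then converge by the implicit function theorem, and (M) holds. If $K_b$ is a point, take normalized Bloch solutions over $\partial K_b^n$ that vanish at a given $x$. A subsequence converges to a nonzero Bloch solution over $K_b$ that vanishes at $x$. Since $x$ is arbitrary, these solutions cannot all be proportional.
\end{proof}

\begin{lemma}\label{lem:open}
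The set of regular potentials is open.
\end{lemma}

\begin{proof}
Let $q$ be regular and $q_n\to q$. Consider a double point of $\Sigma$ over $K_b$. Let $(\kappa',\eps')$ be coordinates centered there, and let $\ell$ be the slope of $\Sigma$, so that $|\ell|<1$. The quadratic part of $\det M$ is a nonzero real multiple of $u_0v_0$, where
\[
u_0=\eps'-\ell\kappa',\qquad v_0=\kappa'-\bar\ell\eps' .
\]
On a small ball, after rescaling, $\det M$ for $q_n$ is as close to $u_0v_0$ as we please when $n$ is large. By Lemma~\ref{lem:asym}(3), the same holds with $\ell=0$, for all $n$, in every bidisc with $|b|$ large.

The holomorphic Morse lemma gives coordinates $u,v$, close to $u_0,v_0$ in $C^1$, in which $F(q_n)$ is $uv=\nu$. Its usual proof, by Taylor's formula and a matrix square root, respects the symmetries. So $\nu$ is real, $\tau_b$ acts by $(u,v)\mapsto(\bar v,\bar u)$, and for $b=0$ the map $\zeta\mapsto-\zeta$ acts by $(u,v)\mapsto(-u,-v)$.

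Take the half $|u|\le|v|$ of this curve. On it, increments of $u$ are no larger than increments of $v$, while $\kappa'$ is $C^1$-close to $(v+\bar\ell u)/(1-|\ell|^2)$. Therefore this half is a holomorphic graph over the $\kappa$-plane. If $\nu=0$, it is a disc through a point with $\xi=b$. If $\nu>0$, its inner boundary is a closed curve on which $\xi=b$. If $\nu<0$ and $b=0$, its inner boundary is a closed curve on which $\eta=0$.

For $b\ne0$ the case $\nu<0$ does not occur. Indeed, on the plane $\xi=b$ the matrix $M$ is, in a real basis, a real $2\times2$ matrix close to a linear one $M_1(\eta)$ whose determinant is a definite form. For each unit vector $y\in\RR^2$, the map $\eta\mapsto M_1(\eta)y$ is invertible. So $M(\eta)y=0$ has a unique solution $\eta(y)=\eta(-y)$ near the center, depending continuously on $y$. Thus the curve has real points, and $\nu\ge0$. If $\nu=0$, then $\eta(y)$ is constant and the kernel is two-dimensional. If $\nu>0$, then $y\mapsto\eta(y)$ identifies $\RR P^1$ with the oval, and the kernel bundle with the tautological bundle. In both cases (M) holds.

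What remains of $\Sigma$ inside $C_N$ is compact and consists of smooth points of $F(q)$. By the implicit function theorem, $F(q_n)$ contains a nearby graph there. It has nearby ovals on which $\xi=b$ or $\eta=0$ as before, and these carry isomorphic line bundles. Outside $C_N$ we also have the graph over $\mathcal N$.

These pieces fit together to give an odd holomorphic function $e_n$ on the complement of a family of disjoint Jordan domains, and it tends to zero at infinity. On the boundary curves, $e_n=s_b\overline{(\kappa-\kappa_b)}$, so $|e_n'|=1$. By the maximum principle, $|e_n'|<1$ in the interior. Extend $e_n$ into the Jordan domains by the same formula. It then satisfies (P1). Its holes are convex and contain no segment on which $|e_n'|<1$, so they are exactly these closed domains and the points with $\nu=0$. Property (P3) follows from Lemma~\ref{lem:asym}(3).
\end{proof}

Let $\lambda_1(\xi)\le\lambda_2(\xi)\le\dots$ be the band functions of $-\Delta+q$.

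\begin{theorem}\label{thm:structure}
Every $q\in\Q$ is regular. In particular, $F(q)=\T\Sigma$ for a unique profile, and (\ref{trace}) holds. The area $A_0$ is positive, zero or negative according as the bottom of the spectrum is positive, zero or negative. In the last case $\lambda_2>0$ everywhere, and
\[
\{\xi:\lambda_1(\xi)\le0\}=S+2\Lambda .
\]
This union is disjoint, $S$ is a convex body whose boundary is analytic with positive curvature, and $\nabla\lambda_1\ne0$ on $\partial S$.
\end{theorem}

\begin{proof}
The potential $0$ is regular with $e=0$. The Bloch solutions over $\kappa_b$ are $e^{\kappa_bz}$ and its conjugate. By convexity, $tq\in\Q$ for $0\le t\le1$. The set of $t$ for which $tq$ is regular is open by Lemma~\ref{lem:open} and closed by Lemma~\ref{lem:closed}.

The complement of the set (\ref{realF}), with the interior of $S+2\Lambda$ also removed, is connected and contains a primitive $b\in\Lambda$. No band function vanishes on it, and $\lambda_1(b)>0$. So $\lambda_1>0$ there. This settles the cases $A_0\ge0$. If $A_0<0$, the zero eigenvalue on $\partial S$ must be $\lambda_1$. By Lemma~\ref{lem:FX} it is simple and has nonzero gradient. So $\lambda_1<0$ inside $S$, and $\lambda_2$ never vanishes.
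\end{proof}

Applied to $q-\lambda$, the theorem covers all energies $\lambda<\lambda_a(q)$ for any potential. The range cannot be enlarged. The function $\lambda_1$ is even about each point of $\Lambda$, so at the energy $\lambda_a$ it has a critical point or meets $\lambda_2$.

\section{Isospectral classes in inverse spectral theory}

We first supplement the curve with data that determine the potential. We then construct potentials from finite data and pass to the limit.

\subsection{Dirichlet points and uniqueness}

\begin{lemma}\label{lem:zeros}
Let $q$ be regular. Its Bloch solutions along $\Sigma$ form a holomorphic line bundle over a neighborhood of $\Omega$. Let $\psi_\kappa$ denote a local generator. For each $x$, the function $\kappa\mapsto\psi_\kappa(x)$ has one simple zero on each oval with $b\ne0$, and no other zero in $\Omega$.
\end{lemma}

\begin{proof}
Put $J=\av{\psi_{-\kappa}\partial\psi_\kappa}$. At a smooth point of $X$, the kernel is a line and the form (\ref{dM}) is nonzero. It annihilates the tangent to the graph of $e$, so $J\ne0$.

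At a double point with $b\ne0$, divide $M|_\Sigma$ by a local parameter. The quotient has rank one at that point, because the quadratic part of $\det M$ is nondegenerate. Its right and left kernels extend $\psi_\kappa$ and $\psi_{-\kappa}$. On these, (\ref{dM}) is a nonzero multiple of the differential of that quadratic part at the tangent vector. So again $J\ne0$. If $K_0=\{0\}$, then $M$ is a scalar with a nondegenerate critical point, and $J$ has a simple zero at $0$.

The function
\[
R(x,\kappa)=\psi_\kappa(x)\,\psi_{-\kappa}(x)/J
\]
does not depend on the choice of generators and is odd in $\kappa$. It is holomorphic on $\Omega$, apart from at most a simple pole at a one-point hole $K_0$. By Lemma~\ref{lem:asym}(2), $\kappa R\to1$ on the contours $C_N$.

On an oval with $s_b=1$, take $\psi_{\pm\kappa}$ real. On an oval with $s_0=-1$, take $\psi_{-\kappa}=\overline{\psi_\kappa}$. In both cases the vanishing of (\ref{dM}) along the oval reads $J\,d\bar\kappa+\bar J\,d\kappa=0$. Hence $R\,d\kappa$ is imaginary on every oval.

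Let $n$ be the number of ovals with $b\ne0$ inside a large $C_N$. Apply the argument principle to $R$, counting zeros on ovals with weight $\frac12$. The contour contributes $-1$ and each oval contributes $+1$. Whether $K_0$ is a point or not, the numerator of $R$ thus has exactly $n$ zeros in this weighted sense. By (M), each of its two factors vanishes on each of the $n$ ovals. This accounts for all the zeros.
\end{proof}

For each oval with $b\ne0$, define the \emph{Dirichlet point} $p_b\in\partial K_b$ as the point whose Bloch solution vanishes at $x=0$. Let $\theta_b$ be the angle of the outward normal to $K_b$ at $p_b$. Put $z_b=\sqrt{A_b}\,e^{i\theta_b}$, with $z_b=0$ if $K_b$ is a point. The spectral data of $q$ are
\[
\Phi(q)=\big(A_0,(z_b)_{b\in\Lambda_+}\big)\;\in\;\D:=\big\{(A_0,(z_b))\in\RR\times\s:\ A_0>-a_*\big\},
\]
where $a_*$ is evaluated at $A_{\pm b}=|z_b|^2$. By Proposition~\ref{prop:areas}, $\D$ is open. Its points correspond to profiles with one marked point on each oval indexed by $\Lambda_+$.

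\begin{lemma}\label{lem:rigid}
Let $G$ be meromorphic near $\Omega$. Suppose that $G$ is real on each oval with $b\ne0$, has at most one simple pole on each of them, and has no other poles. Suppose also that $G(s_0\kappa)=\overline{G(\kappa)}$ on $\partial K_0$, and that $G\to1$ uniformly on the contours $C_N$. Then $G\equiv1$.
\end{lemma}

\begin{proof}
Suppose that $G$ is not constant. It takes a real value somewhere on $\partial K_0$; for $s_0=-1$ this is because $\Im G$ is odd there. By the open mapping theorem and reflection in $\partial K_0$, it takes a real value $t\ne1$ at a point of $\Omega$ on or near $\partial K_0$.

Apply the argument principle to $G-t$ inside a large $C_N$. The contour contributes nothing. Neither does the continuous variation of the argument along any oval: it vanishes where $G$ is real, and for $s_0=-1$ it cancels between opposite points of $\partial K_0$. So the weighted numbers of zeros and poles are equal. But each oval that carries a pole also carries a zero, and we have found one more zero.
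\end{proof}

\begin{proposition}\label{prop:inj}
The map $\Phi$ is continuous and injective on the set of regular potentials.
\end{proposition}

\begin{proof}
A limit of Bloch solutions vanishing at $x=0$ vanishes there. So continuity follows from Lemma~\ref{lem:closed}.

Let $\Phi(q^1)=\Phi(q^2)$. By Proposition~\ref{prop:areas}, the profiles agree. Consider $G=R^1(0,\cdot)/R^2(0,\cdot)$, which is even and is real on all ovals. If $K_0=\{0\}$, the residue theorem shows that both $R^j$ have real residue at $0$, so $G(0)$ is real. On $\partial K_b$ the zeros of $R^j(0,\cdot)$ are $p_b^j$ and $-p_{-b}^j$. One of these two is common to $j=1,2$, so $G$ has at most one simple pole there. Lemma~\ref{lem:rigid} gives $G\equiv1$. Hence $p_b^1=p_b^2$ for all ovals with $b\ne0$.

Now let $\psi^j(x,\kappa)=\psi^j_\kappa(x)/\psi^j_\kappa(0)$. In the quotient $\psi^1(x,\cdot)/\psi^2(x,\cdot)$ the poles at the $p_b$ cancel. By Lemmas~\ref{lem:asym}(2) and~\ref{lem:zeros}, this quotient satisfies the hypotheses of Lemma~\ref{lem:rigid}. So $\psi^1=\psi^2$, and $q^1=q^2$.
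\end{proof}

\subsection{Finite-gap potentials}

Let $\D_0$ be the dense subset of $\D$ on which $A_0\ne0$ and only finitely many $z_b$ are nonzero. The next lemma is the construction of \cite{VN}, applied to the curves of section~2.

\begin{lemma}\label{lem:fg}
Each point of $\D_0$ is $\Phi(q)$ for a regular $q$. The function $e^{-\zeta\cdot x}\psi_\kappa(x)/\psi_\kappa(0)$ is then holomorphic at $\kappa=\infty$ and equals $1$ there.
\end{lemma}

\begin{proof}
Let the profile have $2n$ ovals with $b\ne0$. Normalize $X$ modulo translations and add the points $P_+$ and $P_-$ at infinity on $\Sigma$ and $\tau_0\Sigma$. The result is a compact Riemann surface $Y$, made of two spheres with $2n+1$ holes each, so it has genus $2n$. The local parameters at $P_\pm$ are $1/\kappa$ and $1/\eps$. The map $\tau_0$ induces an antiholomorphic involution $\tau$ that fixes the $2n$ ovals pointwise. The map $\zeta\mapsto-\zeta$ induces an involution $\sigma$ whose only fixed points are $P_\pm$. So $Y/\sigma$ has genus $n$.

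The $\sigma$-invariant, $\tau$-real differentials with at most simple poles at $P_\pm$ form a real space of dimension $n+1$. Choose a nonzero one, $\omega$, that vanishes at the $n$ given points $p_b$, $b\in\Lambda_+$. By symmetry and parity it has at least two zeros on each of the $2n$ ovals. Since it has at most $4n$ zeros, it has no others, and both poles are present. For $b\in\Lambda_+$, let $-p_{-b}$ be its second zero on $\partial K_b$. With $D=\sum_{b\ne0}p_b$, the divisor of $\omega$ is $D+\sigma D-P_+-P_-$.

For fixed $x$, consider the meromorphic functions $\psi$ on $Y\setminus\{P_\pm\}$ with poles bounded by $D$, such that $e^{-\kappa z}\psi$ is holomorphic at $P_+$ and $e^{-\eps\bar z}\psi$ is holomorphic at $P_-$. Call their values there $c_+$ and $c_-$. These functions are the sections of a line bundle of degree $2n$. By the Riemann--Roch theorem there are nonzero ones, and each has $2n$ zeros as a section.

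The space of sections is invariant under $\psi\mapsto\overline{\psi\circ\tau}$. A nonzero invariant section has an odd number of zeros on each of the $2n$ ovals. So it has one on each and no others, and $c_-=\bar c_+\ne0$. The residue theorem for $\psi\,(\psi\circ\sigma)\,\omega$ gives $c_+^2=c_-^2$. Hence the space is one-dimensional, and the section $\psi(x,\cdot)$ with $c_+=1$ depends smoothly on $x$. It has $c_-=\pm1$. Since $\psi(0,\cdot)=1$, continuity gives $c_-=1$, so $\psi$ is invariant.

Write $\psi=e^{\kappa z}(1+h(x)/\kappa+\dots)$ near $P_+$. Then $\partial\bar\partial\psi$ is an invariant section with $c_+=\bar\partial h$. Therefore $\Delta\psi=q\psi$, where $q=4\bar\partial h$ is real and smooth. For $\gamma\in\Gamma$, the function $e^{\zeta\cdot\gamma}$ is single-valued on $Y\setminus\{P_\pm\}$. Uniqueness gives $\psi(x+\gamma,\cdot)=e^{\zeta\cdot\gamma}\psi(x,\cdot)$. So $q$ is periodic and $\Sigma\subset F(q)$.

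For $\kappa\in\operatorname{int}\Omega$, the periodic function $e^{-\zeta\cdot x}\psi$ has no zeros. It is homotopic to a constant, as one sees by moving $\kappa$ to infinity. It follows that, over a point of $\partial K_b$ with $b\ne0$, a solution $\psi(\cdot,\kappa)$ without zeros has argument $b\cdot x$ plus a periodic function. Such a solution is not a multiple of a real one. This gives (M) at the one-point holes.

On an oval, $\psi(\cdot,\kappa)$ is real, so it must have zeros. Thus the zero of the section on that oval does not stay at $p_b$ for all $x$, and $\psi$ does have a pole at $p_b$. In other words, $\psi_\kappa(0)$ has a single simple zero on the oval, at $p_b$. This gives (M) and identifies the Dirichlet point.
\end{proof}

\begin{lemma}\label{lem:apriori}
If $d_n\in\D_0$ converge in $\D$, the corresponding potentials $q_n$ are bounded in $C^\infty$.
\end{lemma}

\begin{proof}
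The profiles and holes converge, by Proposition~\ref{prop:areas} and Lemma~\ref{lem:compact}. We omit the index $n$; all constants are independent of $n$ and $x$. For $\kappa\in\operatorname{int}\Omega$ let
\[
w(x,\kappa)=\log\psi(x,\kappa)-\kappa z-e(\kappa)\bar z,\qquad w(0,\kappa)=0 .
\]
This function is periodic in $x$ and holomorphic in $\kappa$, and it vanishes at $\kappa=\infty$. On an oval with $b\ne0$, $\psi$ is real with at most one zero and one pole. So $\Im w$ is bounded near the oval and has oscillation at most $\pi$ on it. On $\partial K_0$ we have $w(x,s_0\kappa)=\overline{w(x,\kappa)}$.

{\em A bound for $w$.} Let $\varphi_b(t)=t+O(1)$ map $|t|>t_b$ conformally onto $\CC\setminus K_b$. Then $t_b\le\operatorname{diam}K_b$. Fix a small $\delta>0$, and define the curves
\[
O_b=\varphi_b(\{|t|=t_b+\delta\}),\qquad I_b=\varphi_b(\{|t|=\min(2t_b,\,t_b+\delta/2)\}).
\]
By the distortion theorems for univalent functions, the $O_b$ are mutually exterior and stay a fixed distance from all the $I_c$, and $I_b$ has length at most $Ct_b$. Let $B=\sup_b\max_{O_b}|w(x,\cdot)|$, and expand $w\circ\varphi_b=\sum_{j\in\ZZ}a_jt^j$. Taking Fourier coefficients in the boundary conditions gives
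\begin{equation}\label{laurent}
\big|s_b^{\,j}a_{-j}-t_b^{2j}\,\bar a_j\big|\le\pi t_b^{\,j}\qquad(j\ge1).
\end{equation}
Also $|a_j|\le B(t_b+\delta)^{-j}$ for $j\ge0$. Hence $|a_{-j}|\le(\pi+B)t_b^{\,j}$, and $|w|\le C(1+B)$ on $I_b$. Cauchy's formula reads
\begin{equation}\label{cauchy}
w(x,\kappa)=\frac1{2\pi i}\sum_b\oint_{I_b}\frac{w(x,t)}{\kappa-t}\,dt .
\end{equation}
Since $(t_b)$ is bounded in $\s$, it gives $|w|\le C(1+B)/(1+|\kappa|)$ on and outside the curves $O_b$.

Suppose that $B\to\infty$ along some sequence of $n$ and $x$. A subsequence of $w/B$ converges locally uniformly off the limiting holes to a function $f$. By the last estimate, $f\not\equiv0$, and $\max_{O_b}|f|\to0$ as $|b|\to\infty$. The Laurent coefficients of $f$ satisfy (\ref{laurent}) with right side zero. Therefore $f$ is holomorphic near the limiting $\Omega$ and tends to zero at infinity in $\Omega$. Moreover, $\Im f$ is constant on each oval with $b\ne0$, and $f(s_0\kappa)=\overline{f(\kappa)}$ on $\partial K_0$ if this is an oval.

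The union of $\{0\}$, $f(\Omega)$ and the mirror image of $f(\Omega)$ in the real axis is a compact set with nonempty interior. By the open mapping theorem and reflection in $\partial K_0$, its boundary lies in countably many horizontal lines. But every horizontal line through its interior meets its boundary. This contradiction shows that $B$ is bounded.

{\em Regularity.} Expand $w=\sum_{j\ge1}w_j(x)\kappa^{-j}$ and $e=\sum_{j\geq1} e_j\kappa^{-j}$ at infinity. By (\ref{cauchy}) and Lemma~\ref{lem:geom}(1), $\|w_j\|_\infty+|e_j|\le C_j$. Put $\beta_j=e_j+\bar\partial w_j$. The equation for $\psi$ is $\partial\bar\partial w+(\kappa+\partial w)(e+\bar\partial w)=q/4$, that is,
\[
q=4\beta_1,\qquad \partial\bar\partial w_j=-\beta_{j+1}-\sum_{l=1}^{j-1}\beta_{j-l}\,\partial w_l\qquad(j\ge1).
\]
Suppose that every $w_j$ is bounded in $W^{m,p}$ for all $1<p<\infty$; this is true for $m=0$. If $w_1,\dots,w_{j-1}$ are bounded in all the spaces $W^{m+1,p}$, the right side of the $j$-th equation is bounded in $W^{m-1,p}$. So $w_j$ is bounded in $W^{m+1,p}$. Induction on $j$ and then on $m$ bounds $q$ in $C^\infty$.
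\end{proof}

\subsection{Bijective correspondence}\label{sec:bijection}

For $q\in\Q$, denote its isospectral class by
\[
\mathcal M(q)=\{\tilde q\in\Q:\ F(\tilde q)=F(q)\}.
\]

\begin{theorem}\label{thm:main}
The map $\Phi$ is a homeomorphism from $\Q$ onto $\D$. Consequently:
\begin{enumerate}
\item The Fermi curves of the potentials in $\Q$ are exactly the curves $\T\Sigma$ of profiles. They correspond bijectively to the even sequences $(A_b)\in\s$ that satisfy (\ref{range}) and have $A_b\ge0$ for $b\ne0$.
\item The class $\mathcal M(q)$ contains exactly one potential for each choice of a point on every oval $\partial K_b$ with $b\in\Lambda_+$. In the $C^\infty$ topology it is a compact torus, the product of these ovals.
\item The potentials with $-\Delta+q\ge0$ correspond to the whole of $[0,\infty)\times\s$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal R$ be the set of regular potentials. By Proposition~\ref{prop:inj}, $\Phi:\mathcal R\to\D$ is continuous and injective. Given $d\in\D$, take any sequence $d_n\in\D_0$ converging to $d$, with potentials $q_n$ from Lemma~\ref{lem:fg}. By Lemma~\ref{lem:apriori}, the $q_n$ are precompact in $C^\infty$. By Lemma~\ref{lem:closed}, every limit point is regular and has data $d$. Thus $\Phi$ is onto, and $\Phi^{-1}(d_n)\to\Phi^{-1}(d)$. This holds for every convergent sequence from the dense set $\D_0$, so a diagonal argument shows that $\Phi^{-1}$ is continuous.

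The set $\D$ is connected: move $A_0$ to zero and then contract the $z_b$. So $\mathcal R$ is connected. On $\mathcal R$ the continuous function $\lambda_a$ never vanishes, by Lemma~\ref{lem:FX}, and it is positive at $q=0$. Hence $\mathcal R\subset\Q$, and Theorem~\ref{thm:structure} gives $\mathcal R=\Q$. The three consequences follow from Lemma~\ref{lem:FX}, Proposition~\ref{prop:areas} and Theorem~\ref{thm:structure}.
\end{proof}

Since $\Q$ is open, $\mathcal M(q)$ is a connected component of the set of all smooth real potentials with Fermi curve $F(q)$.

We end with three consequences. The first answers the inverse problem for the physical Fermi curve. The second shows that the numbers $p_b+p_{-b}$ play the role of the asymmetry function of \cite{BSSW}. The third is an analog of Borg's theorem at one energy.

\begin{corollary}
Let $q\in\Q$.
\begin{enumerate}
\item Suppose that $0$ lies above the bottom of the spectrum. Then the potentials in $\Q$ that have the same real Fermi curve as $q$ are exactly those in the torus $\mathcal M(q)$.
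\item $q(-x)\equiv q(x)$ if and only if $p_b+p_{-b}=0$ for every oval with $b\ne0$.
\item $A_0\le\pi\av q$, with equality if and only if $q$ is constant.
\end{enumerate}
\end{corollary}

\begin{proof}
In (1), the irreducible component of $F(q)$ through $\partial S$ contains $\Sigma$. Any Fermi curve that contains $\partial S$ therefore contains $\Sigma$, and it equals $F(q)$ by Lemma~\ref{lem:FX}.

For (2), the potential $q(-x)$ has the same profile as $q$. Its Bloch solutions are $\psi_{-\kappa}(-x)$, so its Dirichlet points are $-p_{-b}$. Now apply Proposition~\ref{prop:inj}.

The inequality in (3) follows from (\ref{trace}). Equality means that $A_b=0$ for all $b\ne0$, so that $\mathcal M(q)$ is a single point. This class contains all translates of $q$, so $q$ is constant. Conversely, for constant $q$ the sheet $\Sigma$ lies on $\kappa\eps=q/4$, and there are no ovals with $b\ne0$.
\end{proof}

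We have not treated energies at or above $\lambda_a$ or potentials of finite smoothness, and we have not examined whether $\Phi$ is analytic.

\begin{thebibliography}{99}\small

\bibitem{BSSW} B. M. Brown, K. M. Schmidt, S. P. Shipman and I. Wood. The inverse problem for a spectral asymmetry function of the Schr\"odinger operator on a finite interval. arXiv preprint, 2020.

\bibitem{Ca} L. A. Caffarelli. The obstacle problem revisited. {\em J. Fourier Anal. Appl.} 4 (1998), 383--402.

\bibitem{DKN} B. A. Dubrovin, I. M. Krichever and S. P. Novikov. The Schr\"odinger equation in a periodic field and Riemann surfaces. {\em Dokl. Akad. Nauk SSSR} 229 (1976), 15--18.

\bibitem{FKT} J. Feldman, H. Kn\"orrer and E. Trubowitz. {\em Riemann Surfaces of Infinite Genus}. CRM Monograph Series 20, Amer. Math. Soc., 2003.

\bibitem{GT} J. Garnett and E. Trubowitz. Gaps and bands of one dimensional periodic Schr\"odinger operators. {\em Comment. Math. Helv.} 59 (1984), 258--312.

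\bibitem{IKN} A. Ilina, I. Krichever and N. Nekrasov. Two-dimensional periodic Schr\"odinger operators integrable at an energy eigenlevel. {\em Funct. Anal. Appl.} 53 (2019); arXiv:1903.01778.

\bibitem{KO} R. Kenyon and A. Okounkov. Planar dimers and Harnack curves. {\em Duke Math. J.} 131 (2006), 499--524.

\bibitem{KS} W. Kirsch and B. Simon. Comparison theorems for the gap of Schr\"odinger operators. {\em J. Funct. Anal.} 75 (1987), 396--410.

\bibitem{Kr} I. M. Krichever. Spectral theory of two-dimensional periodic operators and its applications. {\em Russian Math. Surveys} 44:2 (1989), 145--225.

\bibitem{MO} V. A. Marchenko and I. V. Ostrovskii. A characterization of the spectrum of Hill's operator. {\em Math. USSR Sb.} 26 (1975), 493--554.

\bibitem{MT} H. P. McKean and E. Trubowitz. Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points. {\em Comm. Pure Appl. Math.} 29 (1976), 143--226.

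\bibitem{Na} S. M. Natanzon. Nonsingular finite-zone two-dimensional Schr\"odinger operators and Prymians of real curves. {\em Funct. Anal. Appl.} 22 (1988).

\bibitem{PT} J. P\"oschel and E. Trubowitz. {\em Inverse Spectral Theory}. Academic Press, 1987.

\bibitem{Sh} S. P. Shipman. Reducible Fermi surfaces for non-symmetric bilayer quantum-graph operators. {\em J. Spectr. Theory} 10 (2020); arXiv:1712.03315.

\bibitem{VN} A. P. Veselov and S. P. Novikov. Finite-zone, two-dimensional, potential Schr\"odinger operators. Explicit formulas and evolution equations. {\em Soviet Math. Dokl.} 30 (1984), 588--591.

\end{thebibliography}

\end{document}
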